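\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\modu}{mod}
\newcommand{\Ten}{\mathrm{T}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\Ser}{\mathbb{S}}
\newcommand{\iso}{\cong}

\title{Finite dimensionality of higher preprojective algebras is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every $d\geq 4$ no algorithm decides whether the $d$-preprojective algebra of a given algebra of global dimension $d-1$ is finite dimensional. So there is no effective analogue of the Dynkin condition in these dimensions. The main step is to prove that finite dimensionality of quadratic algebras is undecidable. We also construct infinite dimensional higher preprojective algebras all of whose finite dimensional modules are nilpotent. In contrast, higher representation finiteness is decidable in every dimension.
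\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By Gabriel's theorem, the preprojective algebra of an acyclic quiver is finite dimensional precisely when the components of the quiver are Dynkin diagrams. Higher Auslander-Reiten theory replaces the path algebra by an algebra $\Lambda$ of global dimension at most $d-1$, and the preprojective algebra by
\[ \Pi_d(\Lambda)=\Ten_\Lambda\Ext^{d-1}_{\Lambda^\e}(\Lambda,\Lambda^\e) \]
(see \cite{IO13} and the survey \cite{CIM}). The algebra $\Lambda$ is called $\tau_{d-1}$-finite if $\Pi_d(\Lambda)$ is finite dimensional. This is the basic finiteness condition of the theory. For instance, it is the condition under which the generalized cluster category of $\Lambda$ is $\Hom$-finite \cite{Ami09,Guo11}.

Amiot and Oppermann \cite{AO14} studied how to recognize a finite dimensional algebra $\Pi_d(\Lambda)$ from its homological properties. Here we consider the other half of the recognition problem, the one which Gabriel's theorem solves for $d=2$: given $\Lambda$, how can one tell whether $\Pi_d(\Lambda)$ is finite dimensional? Our main result says that in general one cannot.

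\begin{theorem}[Theorem \ref{thm.main}]\label{intro.main}
Let $k$ be a field and $d\geq 4$. There is an algorithm which associates to every Turing machine $m$ a $k$-algebra $\Lambda_m$ of global dimension $d-1$, whose quiver is acyclic with $2(d-1)$ vertices, such that
\[ \dim_k\Pi_d(\Lambda_m)<\infty \quad\Longleftrightarrow\quad m\text{ halts}. \]
\end{theorem}

Hence $\tau_{d-1}$-finiteness, and $\Hom$-finiteness of generalized higher cluster categories, are undecidable. Moreover, no computable function of $\dim\Lambda$ bounds the dimension of the finite dimensional algebras $\Pi_d(\Lambda)$. We do not settle the case $d=3$ of Jacobian algebras (see Remark \ref{rem.three}).

Theorem \ref{intro.main} is deduced from a statement about graded algebras, for which we know no earlier reference.

\begin{theorem}[Theorem \ref{thm.quadratic}]\label{intro.quadratic}
Over any field, it is undecidable whether an algebra given by finitely many generators and by relations of the forms $xy=zt$ and $xy=0$ is finite dimensional.
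\end{theorem}

For inhomogeneous relations undecidability follows from Markov's classical argument, but this argument does not survive homogenization. For graded algebras, Anick \cite{Ani85} proved that one cannot decide whether the Hilbert series equals a given series. For finite dimensionality there is a further difficulty: when the machine halts, \emph{every} long word has to vanish, and not only the words which encode a computation. The same difficulty occurs in the domino problem \cite{Ber66}. We use the idea of self-simulation, which is due to G\'acs \cite{Gac01} and was applied to tilings by Durand, Romashchenko and Shen \cite{DRS12}. The recursion is organized as in the compression argument of \cite{JNVWY}. Our contribution to this scheme is a simulation which works for graded algebras (Proposition \ref{prop.simulation}).

For $d=2$, an infinite dimensional preprojective algebra always has a finite dimensional module which is not nilpotent, coming from a Euclidean subquiver. Our construction shows that this obstruction to finiteness can be absent.

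\begin{theorem}[Theorem \ref{thm.nil}]
For every field and every $d\geq4$ there is an algebra $\Lambda$ of global dimension $d-1$ such that $\Pi_d(\Lambda)$ is infinite dimensional, and all its finite dimensional modules are nilpotent.
\end{theorem}

The proof gives a short construction of an infinite finitely presented nil semigroup. The existence of such a semigroup is a theorem of Ivanov-Pogodaev and Kanel-Belov \cite{IK}.

Finally we consider the $(d-1)$-representation finite algebras. Over an algebraically closed field they correspond, by \cite{AO14}, to the selfinjective graded algebras which are bimodule stably $(1)$-twisted $d$-Calabi-Yau. A short argument with known tools shows that they behave in the opposite way.

\begin{theorem}[Theorem \ref{thm.RF}]
For every $d\geq2$, it is decidable whether an algebra is $(d-1)$-representation finite.
\end{theorem}

\subsection*{Plan of the paper}
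Section \ref{sec.prelim} contains the definitions. Theorems \ref{intro.main} and \ref{intro.quadratic} are proved in Section \ref{sec.main}. Section \ref{sec.nil} deals with finite dimensional modules, and Section \ref{sec.RF} with the representation finite case.

\subsection*{Notation}
We fix a field $k$, and write $D=\Hom_k(-,k)$ and $A^\e=A\otimes_k A^{\rm op}$. Modules are right modules, and paths are composed from left to right. As input or output of an algorithm, a finite dimensional algebra is given by a quiver with admissible relations over the prime field of $k$. We identify a Turing machine with a binary string encoding it, and say that it halts if it halts on the empty input.

\section{Preliminaries}\label{sec.prelim}

\subsection{Higher preprojective algebras}
Let $d\geq2$, and let $\Lambda$ be a finite dimensional algebra, given by a quiver with relations, of global dimension at most $d-1$. We write $\Ser_{d-1}=-\otimes^{\mathbf L}_\Lambda D\Lambda[-d+1]$, an autoequivalence of ${\rm D^b}(\modu\Lambda)$, and
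\[ E=\Ext^{d-1}_{\Lambda^\e}(\Lambda,\Lambda^\e)\iso\Ext^{d-1}_\Lambda(D\Lambda,\Lambda). \]
Then $\tau_{d-1}^{-1}={\rm H}^0\Ser_{d-1}^{-1}=-\otimes_\Lambda E$ on $\modu\Lambda$, and $\Pi_d(\Lambda)=\bigoplus_{j\geq0}E^{\otimes_\Lambda j}$. A $\Pi_d(\Lambda)$-module is \emph{nilpotent} if it is annihilated by $E^{\otimes_\Lambda j}$ for large $j$.

\begin{observation}\label{obs.semi}
The algebra $\Pi_d(\Lambda)$ is finite dimensional if and only if $E^{\otimes_\Lambda j}=0$ for some $j$. For a given $j$ this can be tested by linear algebra. So finite dimensionality, when it holds, can always be verified.
\end{observation}

\subsection{Rules and quadratic algebras}

\begin{definition}
A \emph{rule} on a finite non-empty alphabet $\Sigma$ is a map $f\colon\Sigma^2\to\Sigma^2\cup\{0\}$. We denote by $S(f)$ the semigroup with zero generated by $\Sigma$ subject to the relations $w=f(w)$ for $w\in\Sigma^2$, and we put
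\[ R(f)=k\langle\Sigma\rangle/(w-f(w)\mid w\in\Sigma^2). \]
Let $\nu(f)\in\{1,2,\ldots,\infty\}$ be the supremum of the lengths of the words which are non-zero in $S(f)$.
\end{definition}

Explicitly, call two words equivalent if they are related by a sequence of replacements of factors $w\leftrightarrow f(w)$ with $f(w)\neq0$. A word is zero in $S(f)$ if and only if an equivalent word has a factor $w$ with $f(w)=0$. The other equivalence classes, together with $1$, form a basis of $R(f)$. Thus $R(f)$ is finite dimensional if and only if $\nu(f)<\infty$, whatever the field $k$ is.

\section{Finite dimensional preprojective algebras and the halting problem}\label{sec.main}

\subsection{Main result and strategy of the proof}

\begin{theorem}\label{thm.main}
Let $d\geq4$. One can compute from a Turing machine $m$ an algebra $\Lambda_m$ such that
\begin{enumerate}
\item $\Lambda_m$ has global dimension $d-1$, and its quiver is acyclic with $2(d-1)$ vertices;
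\item $\Pi_d(\Lambda_m)$ is finite dimensional if and only if $m$ halts.
\end{enumerate}
\end{theorem}

The proof has three steps. First we attach to any quadratic algebra $R$ an algebra $\Lambda$ such that $\Pi_d(\Lambda)$ is finite dimensional exactly when $R$ is. Next we show that a rule $f$ on a large alphabet, if it is computed by a small machine, is simulated by a rule $g$ on a small alphabet. Here $\nu(g)\geq2\nu(f)$, and $\nu(g)$ is finite when $\nu(f)$ is. Finally we construct a sequence of rules, each of which simulates the next one for as long as $m$ keeps running.

\subsection{From quadratic algebras to preprojective algebras}\label{sub.algebra}

Let $R=\Ten_k(V)/(W)$, where $2\leq\dim V<\infty$ and $W\subseteq V\otimes V$. Let
\[ H=ke_1\oplus V\oplus ke_2,\qquad V=e_1He_2, \]
be the generalized Kronecker algebra. We identify $V\otimes V$ with $e_1(He_2\otimes e_1H)e_2$, and consider the $H$-bimodules
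\[ \Phi=(He_2\otimes e_1H)/W,\qquad \Omega=\Ext^1_{H^\e}(H,H^\e). \]
Denote by $t\in\Phi$ the class of $e_2\otimes e_1$.

\begin{lemma}\label{lem.kronecker}
\begin{enumerate}
\item The bimodules $H$, $\Phi$ and $\Omega$ have projective dimension at most $1$ over $H^\e$, and $\Ext^1_{H^\e}(\Omega,H^\e)\iso H$.
\item We have $e_2\Ten_H(\Phi)e_2\iso R$ as graded algebras. Under this identification $\Phi^{\otimes_H(j+1)}=H\,R_j\,t\,H$ for all $j\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $H$ is a path algebra, there is a projective bimodule resolution $0\to P_1\to P_0\to H\to0$. The subbimodule $W$ is a sum of copies of the simple projective bimodule $He_1\otimes e_2H$, so $\pd\Phi\leq1$.

A bimodule map $H\to H\otimes H$ sends $1$ to an element $h\otimes e_1+e_2\otimes h'$, with $h\in e_1H$ and $h'\in He_2$, such that $x\otimes h'=h\otimes x$ for all $x\in V$. As $\dim V\geq2$, this forces $h=h'=0$. Hence, writing $(-)^\vee=\Hom_{H^\e}(-,H^\e)$, the sequence $0\to P_0^\vee\to P_1^\vee\to\Omega\to0$ is exact. Dualizing it again gives the last claim.

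(2) The algebra $\Ten_H(\Phi)$ is given by the arrows $V$ from $1$ to $2$, the arrow $t$ from $2$ to $1$, and the relations $\sum x_ity_i$ for $\sum x_i\otimes y_i\in W$. The paths from $2$ to $2$ are the products $(tx_1)\cdots(tx_j)$, which gives the isomorphism. For the second claim, cut a path just before the first and just before the last occurrence of $t$.
\end{proof}

Now let $d\geq4$, and let $A=H_1\times\cdots\times H_{d-1}$ be a product of copies of $H$. We consider the $A$-bimodule
\[ M=M_1\oplus\cdots\oplus M_{d-2}\oplus\Phi. \]
Here $M_i$ is an $(H_i,H_{i+1})$-bimodule, with $M_1=\Omega$ and $M_i=H$ for $i\geq2$, and $\Phi$ is regarded as an $(H_1,H_{d-1})$-bimodule. We define $\Lambda=\Lambda(R)$ to be the trivial extension $A\ltimes M$. Its quiver is acyclic with $2(d-1)$ vertices. Finally, let $\Theta$ be $H$, regarded as an $(H_{d-1},H_1)$-bimodule.

We grade $\Lambda$ by giving \emph{weight} $1$ to the $M_i$ and weight $0$ to $A$ and $\Phi$. The subalgebra of weight $0$ is $\Lambda'=A\oplus\Phi=\Ten_A(\Phi)$.

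\begin{lemma}\label{lem.E}
The algebra $\Lambda$ has global dimension $d-1$. Give $\Theta$ weight $0$. After a shift of the weights of $E$, there is a surjection of graded bimodules $\Lambda\otimes_A\Theta\otimes_A\Lambda\to E$ which is bijective in weight $0$.
\end{lemma}

\begin{proof}
In this proof, tensor powers are taken over $A$. We have $M\otimes_A\Phi=0=\Phi\otimes_AM$. Since $d-2\geq2$, it follows that $M^{\otimes(d-1)}=0$, and that $M^{\otimes(d-2)}$ is the $(H_1,H_{d-1})$-bimodule $\Omega$, placed in weight $d-2$. So the normalized bar resolution of $\Lambda$ relative to $A$ is an exact sequence of graded bimodules
\[ 0\to C_{d-2}\to\cdots\to C_0\to\Lambda\to0,\qquad C_j=\Lambda\otimes_AM^{\otimes j}\otimes_A\Lambda. \]

Each $M^{\otimes j}$ is a sum of copies of $H$, $\Omega$ and $\Phi$, so it has projective dimension at most $1$ over $A^\e$. In any composable sequence of summands of $A\oplus M$, at most one term is different from $H$. Therefore $\Lambda\otimes^{\mathbf L}_AM^{\otimes j}\otimes^{\mathbf L}_A\Lambda\iso C_j$. Inducing a projective resolution of $M^{\otimes j}$, we obtain $\pd_{\Lambda^\e}C_j\leq1$ and
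\[ \Ext^1_{\Lambda^\e}(C_j,\Lambda^\e)\iso\Lambda\otimes_A\Ext^1_{A^\e}(M^{\otimes j},A^\e)\otimes_A\Lambda. \]
It follows that $\pd_{\Lambda^\e}\Lambda\leq d-1$, and that there is an exact sequence
\[ \Ext^1_{\Lambda^\e}(C_{d-3},\Lambda^\e)\to\Ext^1_{\Lambda^\e}(C_{d-2},\Lambda^\e)\to E\to0. \]
By Lemma \ref{lem.kronecker} the middle term is $\Lambda\otimes_A\Theta\otimes_A\Lambda$, with $\Theta$ in weight $-(d-2)$. The left term is concentrated in weights $\geq-(d-3)$. This gives the required surjection. In particular $E\neq0$, so the global dimension of $\Lambda$, which equals $\pd_{\Lambda^\e}\Lambda$, is $d-1$.
\end{proof}

\begin{proposition}\label{prop.reduction}
The algebra $\Pi=\Pi_d(\Lambda(R))$ contains $R$ as a graded subalgebra, whose unit is the idempotent $e_2$ of $H_1$, and
\[ E^{\otimes_\Lambda(j+2)}\subseteq\Pi\,R_j\,\Pi\qquad\text{for all }j\geq0. \]
In particular $\Pi$ is finite dimensional if and only if $R$ is.
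\end{proposition}

\begin{proof}
By Lemma \ref{lem.E} the weights of $\Pi$ are non-negative, and its subalgebra of weight $0$ is
\[ \Ten_{\Lambda'}(\Lambda'\otimes_A\Theta\otimes_A\Lambda')=\Ten_A(\Phi\oplus\Theta). \]
The corner of this algebra at the unit of $H_1$ is $\Ten_H(\Phi\otimes_H\Theta)=\Ten_H(\Phi)$. It contains $R$ by Lemma \ref{lem.kronecker}.

Again by Lemma \ref{lem.E}, the space $E^{\otimes_\Lambda(j+2)}$ is the product $\Lambda\Theta\Lambda\cdots\Lambda\Theta\Lambda$ in $\Pi$, with $j+2$ factors $\Theta$. Between two consecutive factors $\Theta$, only the $(H_1,H_{d-1})$-component of $\Lambda$ contributes. Since $d\geq4$, this component is $\Phi$. So
\[ E^{\otimes_\Lambda(j+2)}=\Lambda\,\Theta\,(\Phi\Theta)^{j+1}\Lambda, \]
and the inclusion follows from Lemma \ref{lem.kronecker}(2).
\end{proof}

\subsection{Simulating a rule}

Let $N\geq2$ and let $\Gamma$ be a finite set. For $1\leq i\leq N$ let $B_i\subseteq\Gamma$ be a non-empty subset and $\pi_i\colon\Gamma\to B_i$ a retraction. We put $B_{N+i}=B_i$, $\pi_{N+i}=\pi_i$ and
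\[ \Sigma=B_1\times\cdots\times B_N. \]
The $\pi_i$ define maps $\pi\colon\Gamma^N\to\Sigma$ and $\pi\colon\Gamma^{2N}\to\Sigma^2$.

\begin{definition}\label{def.machine}
A \emph{machine of width $N$} consists of a finite set of states $K$, a state $s\in K$, and a function $\delta$ on $K\times\{1,\ldots,2N\}\times\Gamma$. Each value $\delta(q,i,\gamma)$ is either \emph{reject}, or a triple $(q',i',\gamma')$ with
\[ q'\in K\sqcup\{*\},\qquad i'=i\pm1\in\{1,\ldots,2N\},\qquad\gamma'\in\Gamma, \]
where $q'=*$ is only allowed if $i'=2N$.

A \emph{configuration} is a triple $(q,i,w)$ of a state, a position, and a tape $w\in\Gamma^{2N}$. The machine runs as usual: if $\delta(q,i,w_i)=(q',i',\gamma')$, it replaces $w_i$ by $\gamma'$ and moves to position $i'$ in state $q'$. It \emph{stops} when it enters $*$. We say that the machine \emph{computes} the rule $f$ on $\Sigma$ if
\begin{enumerate}
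\item from every configuration it eventually stops or rejects;
\item in state $s$ at position $2N-1$ it always moves to the left;
\item for every $w\in\Gamma^{2N}$, the run from $(s,2N-1,w)$ rejects if $f(\pi w)=0$, and otherwise stops with a tape $w'$ such that $\pi w'=f(\pi w)$.
\end{enumerate}
\end{definition}

To a machine computing $f$ we associate a quiver $Q$. Its vertices are
\[ o,\qquad u_1,\ldots,u_{N-1},\qquad l_1,\ldots,l_{2N-1},\qquad r_1,\ldots,r_{2N-1}. \]
We put $u_0=u_N=l_0=r_{2N}=o$ and $u_{N+i}=u_i$. The arrows are the following, where $b\in B_i$, $\gamma\in\Gamma$ and $q\in K$:
\[
\begin{array}{rll}
[b]_i\colon & u_{i-1}\to u_i & (1\leq i\leq N),\\[2pt]
\langle\gamma|_i\colon & l_{i-1}\to l_i & (1\leq i\leq 2N-1),\\[2pt]
|\gamma\rangle_i\colon & r_{i-1}\to r_i & (2\leq i\leq 2N),\\[2pt]
(q,\gamma)_i\colon & l_{i-1}\to r_i & (1\leq i\leq 2N),\\[2pt]
(*,\gamma)_i\colon & l_{i-1}\to u_i & (2\leq i\leq 2N).
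\end{array}
\]
We also write $[b]_{N+i}=[b]_i$ and $(*,\gamma)_1=[\pi_1\gamma]_1$.

We define a rule $g$ on the set of arrows of $Q$ as follows, for all $\beta,\gamma\in\Gamma$.
\begin{itemize}
\item[(R1)] If $\delta(q,i,\gamma)=(q',i+1,\gamma')$, then
$(q,\gamma)_i\,|\beta\rangle_{i+1}\mapsto\langle\gamma'|_i\,(q',\beta)_{i+1}$.

\noindent If $\delta(q,i,\gamma)=(q',i-1,\gamma')$, then
$\langle\beta|_{i-1}\,(q,\gamma)_i\mapsto(q',\beta)_{i-1}\,|\gamma'\rangle_i$.
\item[(R2)] If $\delta(q,i,\gamma)$ is \emph{reject}, then $(q,\gamma)_i\,|\beta\rangle_{i+1}\mapsto0$ for $i<2N$, and $\langle\beta|_{i-1}\,(q,\gamma)_i\mapsto0$ for $i>1$.
\item[(R3)] $(s,\gamma)_{2N-1}\,|\beta\rangle_{2N}\mapsto\langle\gamma|_{2N-1}\,(*,\beta)_{2N}$.
\item[(R4)] $\langle\beta|_{i-1}\,(*,\gamma)_i\mapsto(*,\beta)_{i-1}\,[\pi_i\gamma]_i$ for $2\leq i\leq2N$.
\end{itemize}
Pairs of arrows which are not composable are sent to $0$, and all remaining pairs are fixed. The left hand sides are pairwise distinct; for (R3) this is condition (2) of Definition \ref{def.machine}. Note that $g$ sends a path to $0$ or to a parallel path.

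By a \emph{loop} we mean a non-trivial path from $o$ to $o$.

\begin{proposition}\label{prop.simulation}
The assignment $\psi(b_1,\ldots,b_N)=[b_1]_1\cdots[b_N]_N$ induces an isomorphism from $S(f)$ onto the subsemigroup of $S(g)$ formed by $0$ and the classes of loops. Moreover
\[ N\nu(f)\leq\nu(g)\leq N\nu(f)+4N. \]
\end{proposition}

\begin{proof}
Call a loop \emph{prime} if none of its interior vertices is $o$. Every loop is uniquely a product of primes. By inspection of $Q$, the primes are of three types:
\begin{itemize}
\item[(a)] $[b_1]_1\cdots[b_N]_N$;
\item[(b)] $\langle w_1|_1\cdots\langle w_{i-1}|_{i-1}\,(*,w_i)_i\,[w_{i+1}]_{i+1}\cdots[w_L]_L$, where $L=N$ if $2\leq i\leq N$, and $L=2N$ if $N<i\leq2N$;
\item[(c)] $\langle w_1|_1\cdots\langle w_{i-1}|_{i-1}\,(q,w_i)_i\,|w_{i+1}\rangle_{i+1}\cdots|w_{2N}\rangle_{2N}$, where $q\in K$.
\end{itemize}
We identify a prime of type (c) with the configuration $(q,i,w)$.

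To each prime $P$ we assign $\varphi(P)\in\Sigma\cup\Sigma^2\cup\{0\}$. In type (a) it is the letter $(b_1,\ldots,b_N)$. In type (b) it is $\pi(w_1\cdots w_L)$. In type (c) we run the machine from $(q,i,w)$, and put $\varphi(P)=0$ if it rejects and $\varphi(P)=\pi w'$ if it stops with tape $w'$. We extend $\varphi$ multiplicatively to all loops, and $\psi$ to all words in $\Sigma$, with $\psi(0)=0$. Clearly $\varphi\psi$ is the identity.

\smallskip
\emph{Every loop $P$ equals $\psi\varphi(P)$ in $S(g)$.} We may assume that $P$ is prime. In type (b), apply (R4) repeatedly. In type (c), (R1) carries out the run of the machine. This run is finite, and leads either to $0$ by (R2) or to a prime of type (b) with $i=2N$.

\smallskip
\emph{The map $\psi$ respects the relations of $S(f)$.} Let $w\in\Sigma^2\subseteq\Gamma^{2N}$, and let $P$ be the configuration $(s,2N-1,w)$. By (R3) and (R4) we have $P=\psi(w)$ in $S(g)$. By the previous paragraph we also have $P=\psi\varphi(P)=\psi(f(w))$.

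\smallskip
\emph{The map $\varphi$ respects the relations of $S(g)$.} Any word equivalent to a loop is a loop. So it suffices to show that applying one of (R1)--(R4) to a loop does not change the value of $\varphi$ in $S(f)$. The middle vertex of each left hand side is different from $o$. Hence the left hand side lies inside a single prime factor $P$.
\begin{itemize}
\item[--] (R1) replaces $P$ by the next configuration of the same run, or by the prime of type (b) carrying the final tape. This does not change $\varphi(P)$.
\item[--] If (R2) applies, then $\varphi(P)=0$.
\item[--] (R3) replaces $P=(s,2N-1,w)$, of value $f(\pi w)$, by a prime of value $\pi w$. These are equal in $S(f)$.
\item[--] (R4) moves the symbol $*$ one step to the left and applies $\pi_i$ to one entry of the tape. For $i=N+1$ it also splits $P$ into two primes of length $N$. In all cases the word $\varphi(P)$ is unchanged.
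\end{itemize}

Thus $\varphi$ and $\psi$ induce mutually inverse isomorphisms. Since $\psi$ multiplies lengths by $N$, we get $\nu(g)\geq N\nu(f)$. On the other hand, a non-zero word of $S(g)$ is a path in $Q$, and a path which does not have $o$ as an interior vertex has length at most $2N$. So removing at most $2N$ arrows from each end of a non-zero word leaves a non-zero loop or nothing. This gives the upper bound.
\end{proof}

\subsection{Rules which simulate each other}

Fix a universal Turing machine $U$, with a single one-sided tape, which simulates any given program with polynomial overhead. Put
\[ N_n=2^{\lfloor\sqrt n\rfloor}. \]
We will use that $N_n$ grows faster than any polynomial in $n$, while $\log N_n=o(n)$.

A \emph{parameter} is a triple $(p,m,n)$, where $p$ and $m$ are binary strings of length at most $n$. It defines a rule $f_{p,m,n}$ on the alphabet $\{0,1\}^n$ as follows. Given two letters $a$ and $b$, let $U$ run for $N_n$ steps on the program $p$ with input $(p,m,1^n,a,b)$. If $U$ has then stopped with an output of exactly $2n$ bits, this output is $f_{p,m,n}(ab)$. Otherwise $f_{p,m,n}(ab)=0$.

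We may \emph{pad} a rule by adding letters to its alphabet and sending all pairs containing a new letter to $0$. This does not change the non-zero words of length at least $2$, so it does not change $\nu$.

\begin{lemma}\label{lem.compression}
There is a constant $n_0$, and for each parameter with $n>n_0$ a rule $g_{p,m,n}$ on $\{0,1\}^{n-1}$, such that
\begin{enumerate}
\item up to padding and renaming of letters, $g_{p,m,n}$ is the rule associated to a machine of width $N_n\geq2$ computing $f_{p,m,n}$;
\item $g_{p,m,n}(ab)$ can be computed from $(p,m,1^n,a,b)$ in time polynomial in $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n$ be large and $N=N_n$. Take $B_i=\{0,1\}$ for $1\leq i\leq n$, and let $B_i$ consist of the blank symbol for $n<i\leq N$. The retraction $\pi_i$ sends symbols outside $B_i$ to $0$ in the first case and to the blank in the second. Then $\Sigma$ is identified with $\{0,1\}^n$.

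Provide the tape of length $2N$ with read-only tracks which contain $p$ and $m$ and mark the cells $1$, $n$, $N$, $N+n$ and $2N$. There is a single Turing machine $U'$, whose states and work alphabet $\Gamma$ do not depend on the parameter, with the following behaviour. It starts on cell $2N-1$ with a move to the left, never leaves the tape, and
\begin{itemize}
\item[--] replaces the content $w$ of the tape by $\pi w=ab$;
\item[--] writes down the program $p$ and the input $(p,m,1^n,a,b)$;
\item[--] simulates $N$ steps of $U$, using the mark on cell $N$ to count them;
\item[--] rejects if $f_{p,m,n}(ab)=0$, and otherwise writes the two halves of the output on the cells $1,\ldots,n$ and $N+1,\ldots,N+n$, and stops by a move onto cell $2N$.
\end{itemize}
There is enough space, because the program and the input have length $O(n)$ and the head of $U$ visits at most $N+1$ cells. The run takes fewer than $N^c$ steps, for a constant $c$.

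We turn $U'$ into a machine of width $N$. Since $\delta$ may depend on the position, the read-only tracks can be absorbed into $\delta$. We add to the state a counter with values in $\{0,\ldots,N^c\}$, which is $0$ in the state $s$ and increases at each step. We let the machine reject if the counter overflows, or if $U'$ prescribes no transition allowed by Definition \ref{def.machine}. Then every run is finite, from whichever configuration it starts. So this machine computes $f_{p,m,n}$.

An arrow of the associated quiver is described by a position, a value of the counter, and a bounded amount of further data. This takes $O(\log N)=O(\sqrt n)$ bits. So for large $n$ we may name the arrows by strings of length $n-1$, and pad with the unused strings. Evaluating (R1)--(R4) requires only the fixed table of $U'$, access to $p$ and $m$, and arithmetic on numbers with $O(\sqrt n)$ bits. This proves (2).
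\end{proof}

\begin{lemma}\label{lem.fixed}
There are a string $p$ and a constant $n_1\geq\max(n_0,|p|)$ such that, for every Turing machine $m$ and every $n\geq\max(n_1,|m|)$,
\[ f_{p,m,n}=\begin{cases} 0 & \text{if $m$ halts within $n$ steps,}\\ g_{p,m,n+1} & \text{otherwise.}\end{cases} \]
\end{lemma}

\begin{proof}
Consider the following program, with input $(p',m,1^n,a,b)$. It runs $m$ for $n$ steps. If $m$ halts, it outputs the empty string. Otherwise it outputs $g_{p',m,n+1}(ab)$, the value $0$ being written as the empty string. If $(p',m,n)$ is a parameter with $n\geq n_0$ and $a,b\in\{0,1\}^n$, then by Lemma \ref{lem.compression} this takes time polynomial in $n$.

Let $p$ be the code of this program. Its simulation by $U$ also takes time polynomial in $n$, hence at most $N_n$ steps for all $n$ beyond a constant $n_1\geq\max(n_0,|p|)$. Now take $p'=p$ and compare with the definition of $f_{p,m,n}$.
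\end{proof}

\begin{theorem}\label{thm.quadratic}
One can compute from a Turing machine $m$ a rule $f$, on at least two letters, such that $R(f)$ is finite dimensional if and only if $m$ halts.
\end{theorem}

\begin{proof}
Let $p$ and $n_1$ be as in Lemma \ref{lem.fixed}. Put $n_2=\max(n_1,|m|)$ and $f_n=f_{p,m,n}$ for $n\geq n_2$. The table of $f=f_{n_2}$ can be computed from $m$. If $m$ does not halt within $n$ steps, then Lemmas \ref{lem.compression} and \ref{lem.fixed} and Proposition \ref{prop.simulation} give
\begin{equation}\label{eq.nu}
2\nu(f_{n+1})\leq\nu(f_n)\leq N_{n+1}\bigl(\nu(f_{n+1})+4\bigr).
\end{equation}

Suppose that $m$ halts, and let $n\geq n_2$ be minimal such that it halts within $n$ steps. Then $f_n=0$, so $\nu(f_n)=1$. The right inequality in \eqref{eq.nu} and descending induction show that $\nu(f)<\infty$.

Suppose that $m$ does not halt. Then the left inequality gives $\nu(f)\geq2^j\nu(f_{n_2+j})\geq2^j$ for all $j$, so $\nu(f)=\infty$.
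\end{proof}

\subsection{Proof of Theorem \ref{thm.main}}

Let $f$ be the rule of Theorem \ref{thm.quadratic}, and put $\Lambda_m=\Lambda(R(f))$. This algebra is obtained from the table of $f$ by linear algebra over the prime field. Claim (1) follows from its construction and Lemma \ref{lem.E}, and claim (2) from Proposition \ref{prop.reduction}. \qed

\begin{corollary}
Let $d\geq4$, and consider algebras $\Lambda$ of global dimension $d-1$.
\begin{enumerate}
\item Deciding whether $\Lambda$ is $\tau_{d-1}$-finite, or whether its generalized $(d-1)$-cluster category is $\Hom$-finite, is equivalent to the halting problem.
\item There is no computable function $F$ such that $\dim\Pi_d(\Lambda)\leq F(\dim\Lambda)$ whenever $\Pi_d(\Lambda)$ is finite dimensional.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) For $\tau_{d-1}$-finiteness, combine Theorem \ref{thm.main} with Observation \ref{obs.semi}. The cluster category of a $\tau_{d-1}$-finite algebra is $\Hom$-finite by \cite{Guo11}. The converse holds since $\Pi_d(\Lambda)$ is the endomorphism algebra of the image of $\Lambda$ in this category.

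(2) Given $F$, one could decide finite dimensionality by computing $E^{\otimes_\Lambda j}$ for $j=F(\dim\Lambda)$.
\end{proof}

\section{Finite dimensional modules}\label{sec.nil}

In this section we fix a Turing machine $m$ which does not halt, and keep the notation $f_n$, for $n\geq n_2$, from the proof of Theorem \ref{thm.quadratic}.

\begin{theorem}\label{thm.nil}
Let $d\geq4$. The algebra $\Pi_d(\Lambda_m)$ is infinite dimensional, and all its finite dimensional modules are nilpotent.
\end{theorem}

The proof rests on a descent along the sequence of rules.

\begin{lemma}\label{lem.nil}
For $n\geq n_2$, every element of the infinite semigroup $S(f_n)$ is nilpotent.
\end{lemma}

\begin{proof}
Suppose not. Among all $n\geq n_2$, choose a word $w$ of minimal length whose powers are all non-zero in $S(f_n)$. Up to padding, $f_n$ is the rule associated to a machine of width $N\geq2$ computing $f_{n+1}$. Since $w^2\neq0$, the word $w$ is an oriented cycle in the quiver of this machine, and so it passes through $o$. Hence some cyclic rotation $w'$ of $w$ is a loop. The powers of $w'$ are factors of powers of $w$, so they are non-zero. By Proposition \ref{prop.simulation}, $w'$ corresponds to a word of length $|w|/N$ whose powers are all non-zero in $S(f_{n+1})$. This contradicts the choice of $w$.
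\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.nil}]
The algebra $\Pi_d(\Lambda_m)$ is infinite dimensional by Theorem \ref{thm.main}. Let $X$ be a finite dimensional module. By Proposition \ref{prop.reduction}, the algebra $R=R(f_{n_2})$ acts on $X$. By Lemma \ref{lem.nil}, the semigroup $S(f_{n_2})$ acts by nilpotent operators. Levitzki's theorem says that a semigroup of nilpotent operators on a finite dimensional vector space is strictly triangularizable \cite[Theorem 2.1.7]{RR}. Therefore $XR_j=0$ for $j\geq\dim X$. By Proposition \ref{prop.reduction}, $E^{\otimes_\Lambda(j+2)}$ annihilates $X$ for these $j$.
\end{proof}

\begin{corollary}
The algebra $\Lambda_m$ is not $\tau_{d-1}$-finite, but no non-zero $X\in\modu\Lambda_m$ is a quotient of $\tau_{d-1}^{-j}X$ for any $j\geq1$.
\end{corollary}

\begin{proof}
A surjection $\tau_{d-1}^{-j}X\to X$ makes $Y=\bigoplus_{i=0}^{j-1}\tau_{d-1}^{-i}X$ a finite dimensional $\Pi_d(\Lambda_m)$-module with $YE=Y$. By Theorem \ref{thm.nil} we get $Y=0$.
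\end{proof}

\section{The $(d-1)$-representation finite case}\label{sec.RF}

Let $d\geq2$. We use the following characterization (see \cite[Theorem 3.1]{IO13} and \cite[Section 2]{HIO14}). An algebra $\Lambda$ is \emph{$(d-1)$-representation finite} if and only if its global dimension is at most $d-1$ and, for each indecomposable projective module $P$, there is $j\geq0$ such that $\Ser_{d-1}^{-j}P$ is an injective module.

\begin{theorem}\label{thm.RF}
There is an algorithm which decides whether a given algebra is $(d-1)$-representation finite.
\end{theorem}

The next lemma guarantees that the algorithm terminates. Its proof is the standard count of modules without self-extensions; see \cite{CDIM} for a related use of this idea.

\begin{lemma}\label{lem.rigid}
Assume that $\Lambda$ has global dimension at most $d-1$, and that $\Ser_{d-1}$ acts with finite order on $K_0(\Lambda)$. Then for each indecomposable projective $P$ there is $j>0$ such that $\Ser_{d-1}^{-j}P$ is not a module.
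\end{lemma}

\begin{proof}
Suppose that $X_j=\Ser_{d-1}^{-j}P$ is a module for all $j\geq0$. These modules have only finitely many dimension vectors, and $\Ext^1_\Lambda(X_j,X_j)=\Ext^1_\Lambda(P,P)=0$.

There are only finitely many isomorphism classes of modules without self-extensions in each dimension. Over an algebraically closed field this holds since their orbits in the module variety are open \cite{Gab75}, and the general case follows by the Noether-Deuring theorem. So $X_i\iso X_j$ for some $i<j$, and then $\Ser_{d-1}P\iso X_{j-i-1}$ is a module. This is impossible, since $\Ser_{d-1}P$ is concentrated in degree $d-1>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.RF}]
Assume first that $\Lambda$ is $(d-1)$-representation finite. By \cite[Theorem 1.1]{HI11} its blocks are twisted fractionally Calabi-Yau: a power of the Serre functor is a shift composed with an algebra automorphism. So $\Ser_{d-1}$ has finite order on $K_0(\Lambda)$. Let $\Ser_{d-1}^{-j}P=I$ be injective. The functor $\Ser_{d-1}^{-1}$ preserves ${\rm D}^{\leq0}$ and the functor $\Ser_{d-1}$ preserves ${\rm D}^{\geq0}$. Hence $\Ser_{d-1}^{-i}P=\Ser_{d-1}^{j-i}I$ is a module for $0\leq i\leq j$, whereas $\Ser_{d-1}^{-1}I$ is not.

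The algorithm is now as follows. Check that the global dimension is at most $d-1$, and that the integer matrix of $\Ser_{d-1}$ on $K_0(\Lambda)$ has finite order. If either test fails, the answer is no. Otherwise, for each indecomposable projective $P$, compute $P,\Ser_{d-1}^{-1}P,\Ser_{d-1}^{-2}P,\ldots$ until a term is not a module. This ends by Lemma \ref{lem.rigid}. The answer is yes if and only if, for each $P$, the last module in this sequence is injective.
\end{proof}

\begin{remark}\label{rem.three}
Gabriel's theorem and Theorem \ref{thm.main} leave open exactly one case: is it decidable whether $\Pi_3(\Lambda)$ is finite dimensional? The construction of Subsection \ref{sub.algebra} does not apply there. For $d=3$ the bimodule $\Omega$ is parallel to $\Phi$, so the products of $\Omega$ and $\Theta$ survive in $\Pi_3(\Lambda)$ independently of $R$. We do not know the answer in this case.
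\end{remark}

\begin{thebibliography}{JNVWY}

\bibitem[Ami09]{Ami09} C.~Amiot, \emph{Cluster categories for algebras of global dimension 2 and quivers with potential}, Ann. Inst. Fourier \textbf{59} (2009), 2525--2590.

\bibitem[AO14]{AO14} C.~Amiot and S.~Oppermann, \emph{Higher preprojective algebras and stably Calabi-Yau properties}, Math. Res. Lett. \textbf{21} (2014), 617--647.

\bibitem[Ani85]{Ani85} D.~Anick, \emph{Diophantine equations, Hilbert series, and undecidable spaces}, Ann. of Math. \textbf{122} (1985), 87--112.

\bibitem[Ber66]{Ber66} R.~Berger, \emph{The undecidability of the domino problem}, Mem. Amer. Math. Soc. \textbf{66} (1966).

\bibitem[CDIM]{CDIM} A.~Chan, E.~Darp\"o, O.~Iyama and R.~Marczinzik, \emph{Periodic trivial extension algebras and fractionally Calabi-Yau algebras}, arXiv:2012.11927.

\bibitem[CIM]{CIM} A.~Chan, O.~Iyama and R.~Marczinzik, \emph{Preprojective algebras and generalisations: A short survey}, arXiv:2606.25694.

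\bibitem[DRS12]{DRS12} B.~Durand, A.~Romashchenko and A.~Shen, \emph{Fixed-point tile sets and their applications}, J. Comput. System Sci. \textbf{78} (2012), 731--764.

\bibitem[Gab75]{Gab75} P.~Gabriel, \emph{Finite representation type is open}, in: Representations of algebras, Lecture Notes in Math. \textbf{488}, Springer, 1975, 132--155.

\bibitem[G\'ac01]{Gac01} P.~G\'acs, \emph{Reliable cellular automata with self-organization}, J. Statist. Phys. \textbf{103} (2001), 45--267.

\bibitem[Guo11]{Guo11} L.~Guo, \emph{Cluster tilting objects in generalized higher cluster categories}, J. Pure Appl. Algebra \textbf{215} (2011), 2055--2071.

\bibitem[HI11]{HI11} M.~Herschend and O.~Iyama, \emph{$n$-representation-finite algebras and twisted fractionally Calabi-Yau algebras}, Bull. Lond. Math. Soc. \textbf{43} (2011), 449--466.

\bibitem[HIO14]{HIO14} M.~Herschend, O.~Iyama and S.~Oppermann, \emph{$n$-representation infinite algebras}, Adv. Math. \textbf{252} (2014), 292--342.

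\bibitem[IK]{IK} I.~Ivanov-Pogodaev and A.~Kanel-Belov, \emph{Construction of infinite finitely presented nilsemigroup}, arXiv:1412.5221.

\bibitem[IO13]{IO13} O.~Iyama and S.~Oppermann, \emph{Stable categories of higher preprojective algebras}, Adv. Math. \textbf{244} (2013), 23--68.

\bibitem[JNVWY]{JNVWY} Z.~Ji, A.~Natarajan, T.~Vidick, J.~Wright and H.~Yuen, \emph{$\mathrm{MIP}^*=\mathrm{RE}$}, arXiv:2001.04383.

\bibitem[RR]{RR} H.~Radjavi and P.~Rosenthal, \emph{Simultaneous triangularization}, Universitext, Springer, 2000.

\end{thebibliography}

\end{document}
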